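\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Res{\operatorname{Res}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\GL{\operatorname{GL}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Mat{\operatorname{Mat}}
\newcommand\re{\operatorname{Re}}
\newcommand\E{\mathcal E}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cL{\mathcal L}
\newcommand\g{\mathfrak g}
\newcommand\tW{\widetilde W}
\newcommand\oW{\overline W}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}
\title[Schwartz densities and very stable bundles]{Schwartz densities on the stack of $G$-bundles are smooth on very stable bundles}
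\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus at least two over a local field of characteristic zero. Braverman and Kazhdan conjectured that, for $\re\kappa\ge1/2$, the orbital integrals of Schwartz $\kappa$-densities on $\Bun_G(C)$ converge and are smooth on very stable bundles. This was known for bundles of rank two. We prove it for every split semisimple $G$, and show that on stable bundles the wave front set lies in the global nilpotent cone. They also conjectured that these functions extend continuously to all stable bundles. We prove this for $\SL(2)$ and $\PGL(2)$ in every genus, and disprove it for $\PGL(n)$, $n\ge3$. Finally, for curves with good reduction we show that their lifting of cusp forms from the residue field is an isometry.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Densities on the stack of bundles}
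Throughout, $F$ is a local field of characteristic zero, archimedean or not, $G$ is a split connected semisimple $F$-group, and $C$ is a smooth projective geometrically connected $F$-curve of genus $g\ge2$. We write $\Bun$ for the stack of $G$-bundles on $C$ and $\omega$ for its canonical bundle.

The stack $\Bun$ is exhausted by open substacks $X/H$, with $X$ a smooth variety and $H=\GL(N)$. Consider smooth compactly supported sections $\phi$ of $|\omega|^\kappa\otimes|\omega_{X/\Bun}|$ on $X(F)$; for non-archimedean $F$, smooth means locally constant. The Schwartz space $\cS_\kappa(\Bun)$ of \cite{BK1} is the direct limit of the $H(F)$-coinvariants of these spaces (Hausdorff coinvariants if $F$ is archimedean). For $\kappa=1/2$ it carries the Hecke operators of the analytic Langlands correspondence.

Elements of $\cS_\kappa(\Bun)$ are not functions. To turn them into functions one takes the orbital integral
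\begin{equation}\label{orb}
I(\phi)(x)=\int_{H(F)}\gamma^{-1}\phi(\gamma x)\,d\gamma .
\end{equation}
Even the orbit of a stable bundle need not be closed in $X$, so convergence is a real issue.

\subsection{The conjecture}
A bundle $\E$ is \emph{very stable} if, over $\overline F$, it has no non-zero nilpotent Higgs field $\theta\in H^0(C,\g_\E\otimes\omega_C)$ \cite{La}. Such bundles form a dense open substack $\Bun_{vs}$ of the stack $\Bun_{st}$ of stable bundles. The first two parts of \cite[Conjecture 3.5]{BK1} predict the following.

\smallskip
(A) For $\re\kappa\ge1/2$ the integral \eqref{orb} converges absolutely on $\Bun_{vs}(F)$ and is smooth there.

(B) For real $\kappa\ge1/2$ the resulting section extends continuously to $\Bun_{st}(F)$.
\smallskip

In \cite{BK1}, property (A) is combined with \emph{$\kappa$-boundedness} (part (3) below, announced there as Claim 3.3) under the name \emph{$\kappa$-niceness}. The third part of the conjecture concerns square-integrability (cf.\ \cite{KP2}) and is not our subject.

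Braverman, Kazhdan and Polishchuk \cite{BKP} proved (A) for rank two bundles with fixed determinant, as well as $\kappa$-boundedness in that case for non-archimedean $F$. They rely on an explicit list of the specializations of very stable bundles, which they describe as hard to generalize. Toward (B), Kazhdan and Polishchuk \cite{KP1} proved boundedness of $I(\phi)$ in rank two and odd degree, for non-archimedean $F$, when $C$ has genus 2 or is non-hyperelliptic of genus 3. Our main result is (A) in general.

\begin{Thm}\label{main}
Let $\re\kappa\ge1/2$ and let $\phi$ be as above.
\begin{enumerate}
\item The integral $I(\phi)$ converges absolutely at every point of $\Bun_{vs}(F)$ and is a smooth section of $|\omega|^\kappa$ there.
\item On $\Bun_{st}(F)$ it is locally integrable, and its wave front set consists of nilpotent Higgs fields.
\item If $F$ is non-archimedean, there is an open substack $\mathcal U$ of finite type, independent of $\kappa$, such that $\cS_\kappa(\mathcal U)\to\cS_\kappa(\Bun)$ is an isomorphism. Hence $\Bun$ is $\kappa$-nice.
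\end{enumerate}
\end{Thm}

We do not treat the archimedean analog of (3).

\subsection{Stable bundles}
The answer to (B) depends on the group.

\begin{Thm}\label{cont}
\begin{enumerate}
\item Let $G=\SL(2)$ or $\PGL(2)$ and $\kappa\ge1/2$. Then $I(\phi)$ converges absolutely and is continuous on all of $\Bun_{st}(F)$.
\item Let $G=\PGL(n)$ with $n\ge3$, and assume that $C$ has a line bundle of degree one. Put $m=\lfloor n-(n-1)/g\rfloor$, so that $m\ge2$. For $1/2\le\kappa\le(m-1)/2$ there are a section $\phi\ge0$ and a stable bundle at which $I(\phi)$ tends to $+\infty$. Thus (B) fails.
\end{enumerate}
\end{Thm}

\subsection{Cusp forms}
Suppose that $F$ is non-archimedean, with ring of integers $\cO_F$ and residue field $k=\mathbb F_q$, and that $C$ has a smooth proper model over $\cO_F$. Let $f$ be a finitely supported function on $\Bun(k)$. Choose $X/H$ over $\cO_F$ containing its support. Let $\phi_f$ be the half-density supported on $X(\cO_F)$ which equals $f(\bar x)/\operatorname{vol}H(\cO_F)$ in the integral trivialization; a bar denotes reduction to $k$. In \cite{BK1} this construction produces Hecke eigenfunctions over $F$ from cuspidal eigenfunctions over $k$. Whether they are non-zero is left open there (\S1.2).

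\begin{Thm}\label{cusp}
If $f$ is cuspidal, then for every finitely supported $f'$
\[
\int_{\Bun_{st}(F)}I(\phi_f)\,\overline{I(\phi_{f'})}
=q^{-\dim\Bun}\sum_{\E\in\Bun(k)}\frac{f(\E)\overline{f'(\E)}}{\#\Aut(\E)} .
\]
On the left, too, each point is weighted by the inverse order of its automorphism group. In particular $I(\phi_f)\ne0$ if $f\ne0$.
\end{Thm}

\subsection{The method}
We start from an idea of Braverman and Kazhdan \cite{BK2}, who study framed bundles on $\mathbb P^1$. They compute the line bundle attached to a Harder--Narasimhan stratum by pairing the graded pieces $\g_n$ and $\g_{-n}$. At $\kappa=1/2$ the degrees cancel, and a central element of the Levi subgroup then disposes of the stratum. In genus $g$ the same cancellation leaves a positive multiple of $g-1$. This gives Theorem~\ref{main}(3) and drives the proof of Theorem~\ref{cont}(1).

For the other statements we carry out this cancellation for an arbitrary pair of bundles over a discrete valuation ring which are isomorphic over its fraction field (Section~\ref{S:exp}). An error term appears at finitely many points of the curve. It is the length of a symplectic module, and we absorb it by showing that logarithmic vector fields span an isotropic submodule (Section~\ref{S:iso}). Smoothness comes from a separate fact: a compactified diagonal of $\Bun$ has a simultaneous resolution over $\Bun_{vs}$ (Section~\ref{S:comp}).

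Our compactification is a variant of the one due to Drinfeld, studied in \cite{Sch}; see \cite{Ca} for a local acyclicity theorem of a similar flavor. The use of resolutions to bound wave front sets follows \cite{AD}. The role of very unstable strata goes back to \cite{DG}. The two-form of Section~\ref{S:iso} is a relative of the $K_2$-class of \cite{BD} and of the symplectic form of \cite{FKMM}.

\section{Digression on charts}

\subsection{Orbital integrals}
A \emph{chart} is a smooth morphism $S\to\Bun$ from a variety. A \emph{density on $S$} is a continuous compactly supported section $\phi$ of $|\omega|^\kappa\otimes|\omega_{S/\Bun}|$. For $\E\in\Bun(F)$ let $I(\phi)(\E)\in|\omega|^\kappa_\E$ be the integral of $\phi$ over the $F$-points of the smooth variety $S\times_{\Bun}\{\E\}$. For $S=X$ this is \eqref{orb}. By Fubini's theorem, $I$ is compatible with integration along the fibers of a smooth morphism of charts. Properties of $I(\phi)$, such as smoothness, are tested on charts.

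\subsection{Two charts}\label{two}
Let $S_1,S_2$ be charts with universal bundles $\E_1,\E_2$. The variety $W=S_1\times_{\Bun}S_2$ classifies isomorphisms $h:\E_1\to\E_2$, and its projections $p_j:W\to S_j$ are smooth. The fiber of $\omega$ at $\E$ is $\det R\Gamma(C,\g_\E)$. At each point of $W$ we have an exact sequence
\begin{equation}\label{tan}
0\to H^0(\g_\E)\to TW\to TS_1\oplus TS_2\to H^1(\g_\E)\to0,
\end{equation}
whose last map is the difference of the Kodaira--Spencer maps. It identifies $\omega_W$ with $\omega_{S_1}\otimes\omega_{S_2}\otimes\omega^{-1}$.

Working locally on $S_j$, choose generators $o_j$ of $\omega_{S_j}$ and $\sigma_j$ of $\omega|_{S_j}$. We obtain two nowhere vanishing volume forms on $W$:
\[
\nu_1=o_1o_2/\sigma_1,\qquad \nu_2=o_1o_2/\sigma_2 .
\]
Write a density on $S_1$ as $\phi=\phi_0|o_1||\sigma_1|^{\kappa-1}$, and write $I(\phi)=u\,|\sigma_2|^\kappa$ on $S_2$. Then
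\begin{equation}\label{push}
u\,|o_2|=(p_2)_*\bigl(\phi_0\,|\nu_1|^{1-\kappa}|\nu_2|^{\kappa}\bigr).
\end{equation}

\section{The compactified diagonal}\label{S:comp}

\subsection{The construction}
Fix an irreducible representation $V$ of $G$ with regular highest weight. The closure $\overline G$ of the image of $G$ in $\mathbb P(\operatorname{End}V)$ is the wonderful compactification of the adjoint group. We need one fact about it \cite{DP,EJ}. The map sending $\gamma$ to the graph of $\Ad(\gamma)$ extends to an equivariant morphism $\gamma\mapsto\mathfrak s_\gamma$ from $\overline G$ to the Grassmannian of $\g\oplus\g$, and each $\mathfrak s_\gamma$ is conjugate to $\mathfrak p\times_{\mathfrak m}\mathfrak p^-$ for a pair of opposite parabolic subalgebras. In particular, the second projection of $\mathfrak s_\gamma$ is a parabolic subalgebra, possibly $\g$.

Fix also a faithful representation $V'$. Let $\mathcal H(V)$ be the scheme over $S_1\times S_2$ of homomorphisms $V_{\E_1}\to V_{\E_2}$ on $C$. It is the spectrum of the symmetric algebra of a coherent sheaf. Since $G$ is closed in $\operatorname{End}V'$, the variety $W$ is closed in $\mathcal H(V')$. Let $\oW$ be the reduced closure of $W$ in
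\[
\mathbf P=\mathbb P\bigl(\mathcal H(V)\bigr)\times_{S_1\times S_2}\mathbb P\bigl(\mathcal H(V')\times\mathbb A^1\bigr).
\]
We write points of $\mathbf P$ as $([h_V],[h_{V'}:c])$. Then $\oW$ is proper over $S_1\times S_2$, and $W=\{c\ne0\}$.

We use resolution of singularities in the following form \cite{T1,T2}. To a reduced quasi-excellent noetherian $\mathbb Q$-scheme with an ideal whose zero set is nowhere dense, one can attach a sequence of blow-ups which makes the scheme regular and the ideal a divisor with simple normal crossings support. The sequence does not alter the regular points outside the zero set, and it commutes with pull-back by regular morphisms, up to empty blow-ups.

Applying this to $\oW$ and the ideal $(c)$, we get a smooth variety $\tW\supset W$, proper over $S_1\times S_2$. Its boundary $D=\tW\setminus W$ has simple normal crossings. For $w\in\tW$ let $D_w$ be the intersection of the components of $D$ through $w$.

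\begin{Thm}\label{equi}
Let $w\in\tW(\overline F)$ and $s=p_2(w)$. Every covector in $T^*_sS_2$ which vanishes on $dp_2(T_wD_w)$ is the pull-back of a nilpotent Higgs field. In particular, if $\E_{2,s}$ is very stable, then $D_w\to S_2$ is smooth at $w$.
\end{Thm}

\begin{proof}
We work over $\overline F$, and first construct vector fields on $\oW$. Let $\bar w\in\oW$ be the image of $w$, and choose $x\in C$ at which the homomorphism $h_V$ given by $\bar w$ is non-zero. Choose an affine neighborhood $Y$ of $\bar w$ on which both tautological line bundles are trivial. After shrinking $Y$, there is an affine open $O\subset C\times Y$ containing $x\times Y$ on which $h_V$ has no zeros. Over $O$ the class $[h_V]$ is a section of the twist of $\overline G$ by $(\E_1,\E_2)$. So it defines a subbundle $\mathfrak s\subset\g_{\E_1}\oplus\g_{\E_2}$.

Let $(\xi_1,\xi_2)$ be a section of $\mathfrak s$ over the affine scheme $O\setminus(x\times Y)$. Then $\xi_2h_V=h_V\xi_1$ and $\xi_2h_{V'}=h_{V'}\xi_1$, because this holds over the dense subset $W\cap Y$. Put $Y[\epsilon]=Y\times\operatorname{Spec}\overline F[\epsilon]/(\epsilon^2)$. Glue the constant deformations of $\E_j$ over $O$ and $(C\setminus x)\times Y$ by $1+\epsilon\xi_j$. The maps $h_V$ and $h_{V'}$ glue as well. Since $S_j\to\Bun$ is smooth and $Y$ is affine, the deformed bundle is induced by a map $Y[\epsilon]\to S_j$ extending $p_j$. Keeping $c$ unchanged, we get a map $Y[\epsilon]\to\mathbf P$. It sends the schematically dense open subset $(W\cap Y)[\epsilon]$ into $W$, so it lands in $\oW$. It is therefore a vector field $\partial$ on $Y$, and it preserves the ideal $(c)$.

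Next we lift $\partial$ to $\tW$. Put $A=\cO(Y)$. The inclusion $A\to A[[\tau]]$ is a regular morphism of excellent rings, and $\exp(\tau\partial)$ is an automorphism of $A[[\tau]]$ preserving $(c)$. By functoriality this automorphism lifts to the pull-back of $\tW$. Reducing modulo $\tau^2$, we get a lift of $\partial$ which preserves the ideal generated by $c$. In characteristic zero such a vector field is tangent to every component of $D$. Hence its value at $w$ lies in $T_wD_w$.

Now let $\theta$ be a covector as in the statement. It kills $dp_2(\partial)$ for all the fields just constructed. The map $Y[\epsilon]\to S_2$ may be changed by any section of $p_2^*T_{S_2/\Bun}$. So $\theta$ kills the kernel of the Kodaira--Spencer map, that is, $\theta$ is a Higgs field. By Serre duality,
\[
\Res_x\la\theta,\xi_2\ra=0
\]
for all sections $(\xi_1,\xi_2)$ of $\mathfrak s$ on the affine curve $O_{\bar w}\setminus x$; here and below $\la\,,\ra$ is the Killing form. We may multiply such a section by a function of any given order at $x$, so $\la\theta,\xi_2\ra=0$ identically. Thus at a general point of $C$ the value of $\theta$ is orthogonal to a parabolic subalgebra, and is therefore nilpotent.
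\end{proof}

\section{The exponents along the boundary}\label{S:exp}

Let $D_0$ be a component of $D$, and put $a_j=1+\operatorname{ord}_{D_0}(\nu_j)$. These integers do not depend on the choice of $o_j,\sigma_j$.

\begin{Thm}\label{exp}
\begin{enumerate}
\item We have $a_1+a_2\ge2g-2$.
\item If $S_2$ parametrizes semistable bundles, then $a_2\ge a_1$. If it parametrizes stable bundles, then $a_2>a_1$. The same holds with the indices exchanged.
\end{enumerate}
\end{Thm}

The proof occupies this section, except for a local statement proved in Section~\ref{S:iso}.

\subsection{Lattices}
Let $R$ be the local ring of $\tW$ at the generic point of $D_0$, with uniformizer $t$, fraction field $K$ and valuation $v$. We have two bundles $\E_1,\E_2$ on the regular surface $C_R$ and an isomorphism $h$ between them on $C_K$.

By the Cartan decomposition, over the strict henselization at the generic point of the special fiber there are trivializations in which
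\begin{equation}\label{cartan}
h=\lambda(t)
\end{equation}
for a cocharacter $\lambda$. We have $\lambda\ne0$. Otherwise $h$ would extend to $C_R$ by normality, and the generic point of $D_0$ would lie in $W$.

Use $h$ to identify the two adjoint bundles on $C_K$, and call the result $\g_K$. A \emph{lattice} is a coherent subsheaf $\Lambda\subset\g_K$ on $C_R$ with $\Lambda[1/t]=\g_K$. For a coherent sheaf killed by a power of $t$, let $\chi$ be its Euler characteristic, computed with lengths over $R$. For lattices $\Lambda\subset\Lambda'$ we have
\begin{equation}\label{det}
\det R\Gamma(\Lambda)=t^{\chi(\Lambda'/\Lambda)}\det R\Gamma(\Lambda').
\end{equation}
Put
\[
\Lambda_j=\g_{\E_j},\quad\Lambda^-=\Lambda_1\cap\Lambda_2,\quad\Lambda^0=\Lambda_1+\Lambda_2,\quad\Lambda^+=(\Lambda^0)^{\vee\vee}.
\]
The $\Lambda_j$ are self-dual for the Killing form. Hence $\Lambda^-$ and $\Lambda^+$ are dual to each other and locally free. The sheaf $Q=\Lambda^+/\Lambda^0$ is supported at finitely many points. Put $\delta=\chi(Q)$.

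\begin{Lem}\label{RR}
Let $r\ge1$ be the generic length of $\Lambda^0/\Lambda_2$ along the special fiber. Then
\[
\chi(\Lambda^0/\Lambda_1)+\chi(\Lambda^0/\Lambda_2)=-2(g-1)r-\delta .
\]
If the special fiber of $\E_2$ is semistable, then $\chi(\Lambda^0/\Lambda_1)\ge\chi(\Lambda^0/\Lambda_2)$, with strict inequality if it is stable.
\end{Lem}

\begin{proof}
We have $r\ge1$ because $\lambda\ne0$. Filter $\mathcal N=\Lambda^0/\Lambda_2\simeq\Lambda_1/\Lambda^-$ by the kernels of the powers of $t$. The graded pieces $\mathcal N_i$ embed in $\Lambda_2/t\Lambda_2$, so they are vector bundles on the special fiber. Their total rank is $r$; let $d$ be their total degree. The special fiber has trivial normal bundle. Hence $\Lambda^+/\Lambda_1=\mathcal Ext^1(\mathcal N,\cO)$ has a filtration with graded pieces $\mathcal N_i^\vee$. By Riemann--Roch,
\[
\chi(\Lambda^0/\Lambda_2)=d-(g-1)r,\qquad\chi(\Lambda^+/\Lambda_1)=-d-(g-1)r .
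\]
The degree cancels in the sum, and the first assertion follows.

If the special fiber of $\E_2$ is semistable, then $\Lambda_2/t\Lambda_2$ is semistable of degree zero \cite{RR}. Thus $d\le0$ and $\chi(\Lambda^0/\Lambda_2)\le-(g-1)r$. On the other hand, $\Lambda^0/\Lambda_1$ is a quotient of $\Lambda_2$. The graded pieces of its $t$-adic filtration are quotients of $\Lambda_2/t\Lambda_2$, of total rank $r$ and of non-negative degree. So $\chi(\Lambda^0/\Lambda_1)\ge-(g-1)r$. By \eqref{cartan}, the first piece modulo torsion is the bundle $\g/\mathfrak p$ of a reduction to a proper parabolic subgroup. In the stable case its degree is positive.
\end{proof}

\subsection{Tangent lattices}
Let $\mathcal T$ be the pull-back of $TS_1\oplus TS_2$ to $R$. The isomorphism $h$ is a section over $C_K$ of the scheme $\mathcal I=\underline{\operatorname{Isom}}(\E_1,\E_2)\to C\times S_1\times S_2$. The space $TW\otimes K$ of $F$-derivations of $K$ equals $H^0(C_K,h^*T_{\mathcal I/C})$.

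\'Etale local trivializations of $\E_j$ on $C\times S_j$ split $h^*T_{\mathcal I/C}$ as $\g_K\oplus(\mathcal T\otimes\cO_{C_K})$. The first component of a derivation $\partial$ is then $h^{-1}\partial h$, where $\partial$ acts trivially on $\cO_C$. A change of trivializations changes the splitting by a map $\mathcal T\to\Lambda^0$. Thus the sheaves $\Lambda^0\oplus(\mathcal T\otimes\cO_{C_R})$ glue. Let $L\subset TW\otimes K$ be the $R$-lattice of global sections of the glued sheaf. There is an exact sequence
\[
0\to H^0(\Lambda^0)\to L\to\mathcal T\to H^1(\Lambda^0)\to0
\]
which becomes \eqref{tan} over $K$. It is exact on the right because $\mathcal T$ maps onto $H^1(\Lambda_1)\oplus H^1(\Lambda_2)$, the charts being smooth, and because $H^2(\Lambda^-)=0$. So $\det L=\det\mathcal T\otimes\det R\Gamma(\Lambda^0)$. The form $\nu_j$ generates the dual of $\det\mathcal T\otimes\det R\Gamma(\Lambda_j)$, and \eqref{det} gives
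\begin{equation}\label{val}
v\bigl(\nu_j(\det L)\bigr)=-\chi(\Lambda^0/\Lambda_j).
\end{equation}

Let $\Theta\subset TW\otimes K$ be the lattice of logarithmic derivations, that is, those preserving $R$ and $tR$. By definition,
\[
a_j=v\bigl(\nu_j(\det\Theta)\bigr).
\]
For $\partial\in\Theta$ the class of $h^{-1}\partial h$ modulo $\Lambda^0$ can be computed in any trivializations over a strict henselization or a completion of $C_R$, since $\partial$ preserves these rings. In the trivializations \eqref{cartan} we get $(\partial t/t)\,d\lambda(1)\in\Lambda_1$. So the class vanishes in codimension one, and is a section of $Q$. This gives an embedding
\[
(\Theta+L)/L\hookrightarrow H^0(Q).
\]

\begin{Prop}\label{half}
The length of $(\Theta+L)/L$ is at most $\delta/2$.
\end{Prop}

We postpone the proof to Section~\ref{S:iso}.

\subsection{Proof of Theorem~\ref{exp}}
By \eqref{val} and Proposition~\ref{half},
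\[
a_j\ge v\bigl(\nu_j(\det(\Theta+L))\bigr)\ge-\chi(\Lambda^0/\Lambda_j)-\delta/2 .
\]
Adding these and using Lemma~\ref{RR}, we get $a_1+a_2\ge2(g-1)r$. Also $a_2-a_1=v(\nu_2/\nu_1)=\chi(\Lambda^0/\Lambda_1)-\chi(\Lambda^0/\Lambda_2)$, so (2) follows from the same lemma. \qed

\section{Proof of Theorem~\ref{main}}

\subsection{Parts (1) and (2)}
Let $S_2$ be a chart of $\Bun_{st}$. By a partition of unity we may assume that $\phi$ lives on an open subset $S_1\subset X$ and that \eqref{push} applies. The map $p_2$ is proper on the support of $\phi_0$ in $\tW(F)$. Near a point $w\in\tW(F)$ choose coordinates $y_1,y_2,\dots$ in which $D=\{y_1\cdots y_l=0\}$. The measure in \eqref{push} takes the form
\begin{equation}\label{mono}
\phi_1(y)\prod_{i\le l}|y_i|^{s_i-1}\,|dy|,\qquad
s_i=\frac{a_1+a_2}2+\Bigl(\kappa-\frac12\Bigr)(a_2-a_1).
\end{equation}
Here $\phi_1$ is smooth, and $a_1,a_2$ belong to the component $y_i=0$. By Theorem~\ref{exp}, $\re s_i\ge g-1>0$. So the measure is locally finite, and $u$ is locally integrable.

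The wave front set of \eqref{mono} at $w$ lies in the conormal space to $D_w$. A covector can lie in the wave front set of a proper direct image only if its pull-back at some point is zero or lies in the wave front set upstairs (\cite[\S8.2]{Ho}, \cite{He}, \cite{AD}). Now Theorem~\ref{equi} gives (2).

If $p_2(w)$ is very stable, Theorem~\ref{equi} lets us include a coordinate system of $S_2$ among the $y_i$ with $i>l$. After a partition of unity on $\tW(F)$, the function $u$ is locally a finite sum of integrals of \eqref{mono} over the remaining coordinates, with $\phi_1$ smooth and compactly supported. The singular factor is integrable and does not involve the coordinates of $S_2$. Hence each integral converges absolutely everywhere and is smooth. This proves (1).

\subsection{Part (3)}
Choose an open substack $\mathcal U$ of finite type containing all bundles whose Harder--Narasimhan coweight $\mu$ satisfies $\la\mu,\alpha\ra\le2g-2$ for every simple root $\alpha$ (see \cite[\S7]{DG}). Let $\E\in\Bun(F)$ lie outside $\mathcal U$, and pick $\alpha$ with $\la\mu,\alpha\ra>2g-2$. Let $\lambda$ be a cocharacter which is a positive multiple of the corresponding fundamental coweight. It defines a grading $\g=\bigoplus\g_n$ and a parabolic subgroup $P$ with Levi factor $M$.

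The canonical reduction of $\E$ induces bundles $\E_P$ and $\E_M$. Write $\mathcal G_n$ for the twist of $\g_n$ by $\E_M$. For $n>0$ it is an iterated extension of semistable bundles of slope $>2g-2$, so $H^1(\mathcal G_n)=H^0(\mathcal G_{-n})=0$. It follows that $\E_P$ is induced from $\E_M$, and $\lambda$ defines a cocharacter of $A=\Aut(\E)$. The group $A$ preserves $\E_P$. It is an extension of $\Aut(\E_M)$ by a unipotent group, and $\lambda$ is central in $\Aut(\E_M)$.

We now argue as in \cite{BK2}. Put $d=\sum_{n>0}n\deg\mathcal G_n$ and $r=\sum_{n>0}n\dim\g_n$; both are positive. The weight of $\lambda$ on $\omega_\E$ is $\sum_nn\chi(\mathcal G_n)=2d$. Its weight on $\det\Lie A$ is $\sum_{n>0}n\chi(\mathcal G_n)=d-(g-1)r$. So the character $\psi=|\omega_\E|^\kappa\otimes|\det\Lie A|^{-1}$ of $A(F)$ satisfies
\[
\psi(\lambda(a))=|a|^{(2\kappa-1)d+(g-1)r},
\]
and the exponent has positive real part. Coinvariants under a unipotent group are exact, and central elements act trivially on homology. Hence the smooth homology $H_*(A(F),\psi)$ vanishes. By Shapiro's lemma \cite[\S3.1]{BKP}, this is the homology of $H(F)$ with coefficients in the compactly supported smooth sections on the orbit of $\E$.

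Let $X/H\supset\mathcal U$, and let $Z\subset X$ be the complement of the preimage of $\mathcal U$. By Rosenlicht's theorem, $Z$ has a finite invariant stratification whose strata admit geometric quotients. On $F$-points, each fiber of a quotient map is a disjoint union of open $H(F)$-orbits. The homology of the sections on a stratum is the space of compactly supported sections of a sheaf on the quotient, whose stalks are the homology groups of the fibers \cite[\S3.2]{BKP}. It therefore vanishes. Long exact sequences give the same vanishing for $Z$, and then the isomorphism $\cS_\kappa(\mathcal U)\simeq\cS_\kappa(X/H)$. \qed

\section{Proof of Theorem~\ref{cont}}

\subsection{Reduction to split bundles}
Let $G=\SL(2)$ or $\PGL(2)$, with maximal torus $T$ and opposite Borel subgroups $B,B^-$. Fix $\kappa\ge1/2$ and a chart $S_2$ of $\Bun_{st}$. Let $S$ be a chart and let $s\in S(F)$ lie above a bundle $\E$. Call $\E$ \emph{good} if, for all densities $\phi$ supported near $s$, the integral $I(\phi)$ converges absolutely and is continuous on $S_2(F)$. This does not depend on $(S,s)$. Indeed, any two such pairs are dominated by a third, and integration along a submersion is locally surjective on non-negative densities. Goodness is an open condition, and we must show that all bundles are good.

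If $S$ parametrizes semistable bundles, Theorem~\ref{exp}(2), applied in both directions, shows that $D$ is empty. So $W$ is proper over $S\times S_2$, and semistable bundles are good.

Let $\E$ be unstable. Its canonical $B$-reduction and the positive root give a line bundle $\cL$ of degree $d>0$. We use induction on $d$. Scaling the extension class shows that $\E$ lies in every neighborhood of the associated split bundle. So we may assume that $\E$ is induced from a $T$-bundle.

\subsection{Contraction by the torus}
Choose a family of $T$-bundles over a smooth affine variety $J$, containing the given one at $j_0\in J(F)$, with bijective Kodaira--Spencer map at $j_0$. Put $\mathsf X=H^1(\cL^{-1})$ and $\mathsf Y=H^1(\cL)$. Cover $C$ by two affine open sets. Represent $x\in\mathsf X$ and $y\in\mathsf Y$ linearly by \v Cech cocycles, and extend these over $J$. Regluing by $\exp(x)\exp(y)$ gives a $T$-equivariant family of $G$-bundles over $\mathsf X\times J\times\mathsf Y$. Its Kodaira--Spencer map is bijective at $s_0=(0,j_0,0)$. So it is a chart on a $T$-invariant neighborhood $S$ of $s_0$.

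The Harder--Narasimhan stratum of $\E$ is smooth of codimension $\dim\mathsf X$ and contains $\{x=0\}$. Hence near $s_0$ the points with $x\ne0$ are less unstable than $\E$, and they are good by induction.

Shrinking $S$, choose $T$-semi-invariant generators of $\omega_S$ and $\omega|_S$, and use them to regard densities as functions. Take $\tau\in T(F)$ acting by $(x,j,y)\mapsto(ax,j,a^{-1}y)$ with $|a|<1$. It acts on $\det T_{s_0}S$ by $a^{2d-h^0(\cL)}$ and on $\omega_\E$ by $a^{-2d}$. Since $I$ is invariant under transport of densities by $\tau$, we get
\[
I(\phi\circ\tau^{-1})=|a|^eI(\phi),\qquad e=2\kappa d-h^0(\cL).
\]

Choose a continuous function $\rho\ge0$, compactly supported in a small punctured ball in $\mathsf X$, with $\sum_{n\ge0}\rho(a^{-n}x)=1$ for small $x\ne0$. For $\phi$ supported near $s_0$ put
\[
\phi_n(x,j,y)=\rho(x)\,\phi(a^nx,j,a^{-n}y).
\]
These functions are uniformly bounded. They are supported in a fixed compact set $\Pi$ of good points, and $\|y\|=O(|a|^n)$ on the support of $\phi_n$. Stable bundles do not occur on $\{x=0\}$, so
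\begin{equation}\label{series}
I(\phi)=\sum_{n\ge0}|a|^{ne}I(\phi_n),
\end{equation}
and likewise for $|\phi|$. The sections $I(\phi_n)$ are continuous and locally uniformly bounded. If $e>0$, the series converges locally uniformly and $\E$ is good.

\subsection{The case $e=0$}
By Clifford's theorem and Riemann--Roch we have $h^0(\cL)\le d$, with equality only if $d\le2$. So it remains to treat $\kappa=1/2$ and $h^0(\cL)=d\in\{1,2\}$. The degree of instability has locally constant parity, so $\Pi$ consists of semistable bundles. Locally on $S_2(F)$, the integrals $I(\phi_n)$ are thus taken over the fibers of $p_2$ inside a fixed compact subset of $W(F)$.

We claim that $y$ does not vanish identically near any point of such a fiber. Granting this, the Weierstrass preparation theorem and compactness bound the volume of $\{\|y\|\le\varepsilon\}$ in these fibers by $O(\varepsilon^\theta)$, uniformly, for some $\theta>0$. Then $I(|\phi_n|)=O(|a|^{n\theta})$, and \eqref{series} again converges locally uniformly.

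Suppose the claim fails on the fiber over a stable bundle. This fiber is smooth of dimension $h^0(\g_\E)=d+1$. The locus $\{y=0\}$ maps to $\Bun_{B^-}$, and near $s_0$ this map is smooth of relative dimension one. So the stable bundle has a family of $B^-$-reductions of dimension at least $d$. Over $\overline F$ we obtain a stable vector bundle $E$ of rank two and an irreducible family, of dimension at least $d$, of line subbundles $M\subset E$ for which $\cL_M=M^{-2}\otimes\det E$ has degree $d$. The tangent space to the scheme of subbundles is $H^0(\cL_M)$, so $h^0(\cL_M)\ge d$.

If $d=2$, then $\cL_M$ is the hyperelliptic bundle. If $d=1$, then $\cL_M=\cO(p_M)$ for a point $p_M$. For two distinct subbundles, the determinant of $M\oplus M'\to E$ vanishes at a single point $p$, so $p_M+p_{M'}\sim2p$. Thus $p_{M'}$ is either $p_M$ or its hyperelliptic conjugate. In both cases $\cL_M$ takes finitely many values, so the isomorphism class of $M$ is constant in the family. Therefore $h^0(M^{-1}\otimes E)\ge d+1\ge2$.

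But $M^{-1}\otimes E$ is stable of slope at most one, so its non-zero sections have no zeros. Two independent sections would then trivialize it. This contradiction proves the claim and Theorem~\ref{cont}(1).

\subsection{The counterexample}
We use the extensions studied in \cite{BGN}. Let $E'$ be stable of degree one, and let
\[
0\to\cO^m\to E\to E'\to0
\]
be given by $m$ linearly independent classes in $H^1(E'^\vee)$. Then $E$ is stable. Indeed, a proper subbundle of positive degree must map onto $E'$ and meet $\cO^m$ in a proper subsheaf of degree zero. That subsheaf is a trivial direct summand, and we get a linear relation between the classes.

With $m=1$, this produces stable bundles of degree one and of every rank over $F$, starting from a line bundle. Now take $m$ as in the theorem and $E'$ of rank $n-m$. Since $h^1(E'^\vee)=1+(n-m)(g-1)\ge m$, we obtain a stable bundle $E$ of rank $n$.

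Push the extension out along all $l\in\Mat_m$. This gives a map $\Mat_m/\GL(m)\to\Bun$ which sends $1$ to $\mathbb P(E)$ and $0$ to $\mathbb P(\cO^m\oplus E')$. Choose $X/H$ containing its image. The scalars contract $\Mat_m$ to $0$, so every $\GL(m)$-equivariant vector bundle on $\Mat_m$ is the product of $\Mat_m$ with its fiber at $0$. Applying this to the pull-back of the $H$-torsor $X$, we get an embedding $\GL(m)\subset H$ and an equivariant lift $\iota:\Mat_m\to X$. Applying it to $\omega$, we see that $\iota^*\omega$ is given by the character
\[
{\det}^{\chi(E'^\vee)-\chi(E')}={\det}^{-2}.
\]

Let $\phi\ge0$ be positive at $\iota(0)$. Compute \eqref{orb} at $x=\iota(1)$ by integrating first over the cosets $\gamma\GL(m,F)$. The inner integral is
\[
\int_{\Mat_m(F)}\phi_\gamma(l)\,|\det l|^{2\kappa-m}\,dl,
\]
where $dl$ is additive Haar measure and $\phi_\gamma\ge0$ is continuous. For $\gamma$ near $1$ we have $\phi_\gamma(0)>0$. Since $2\kappa-m\le-1$, the inner integral is then infinite. So $I(\phi)(x)=+\infty$, and Fatou's lemma gives $I(\phi)(x')\to+\infty$ as $x'\to x$. Very stable points are dense in $X(F)$, so no continuous extension exists. \qed

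\section{Proof of Theorem~\ref{cusp}}

\subsection{Pairs of integral models}
Let $\varpi$ be a uniformizer of $F$. By \eqref{orb}, $I(\phi_f)(\E)$ is the sum of $f(\bar\E_1)|\sigma_1|^{1/2}$ over all models $\E_1$ of $\E$ on $C_{\cO_F}$, where $\sigma_1$ is an integral generator of $\omega$ at $\E_1$. So the left side of Theorem~\ref{cusp} equals
\begin{equation}\label{triples}
\int_{\mathcal W}f(\bar\E_1)\,\overline{f'(\bar\E_2)}\;|\sigma_1\sigma_2|^{1/2}.
\end{equation}
Here $\mathcal W$ is the groupoid of triples $(\E_1,\E_2,h)$, with $\E_j\in\Bun(\cO_F)$ and $h$ an isomorphism over $F$. It is locally isomorphic to $\Bun(F)$, and the non-stable locus has measure zero.

Take $S_1=S_2=X$ in \ref{two}. Then \eqref{triples} is $\operatorname{vol}(H(\cO_F))^{-2}$ times an integral against $|\nu_1\nu_2|^{1/2}$ over the part of $W(F)$ above $X(\cO_F)^2$. It converges absolutely by Theorem~\ref{exp}(1).

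Call a pair of local trivializations of a triple \emph{standard} if $h=\lambda(\varpi)$ in it, with $\lambda$ dominant. Standard pairs exist on an \'etale neighborhood of the generic point of $C_k$, and $\lambda$ is unique. If $\lambda=0$, then $h$ is integral. These triples form $\Bun(\cO_F)$ and contribute the right side of Theorem~\ref{cusp}. We show that the others contribute zero.

\subsection{Vanishing for $\lambda\ne0$}
Let $P=MU$ be the parabolic subgroup with Lie algebra $\bigoplus_{i\ge0}\g_i$ for the grading by $\lambda$. Two standard trivializations of $\E_1$ differ modulo $\varpi$ by an element of $P$. So $\bar\E_1$ acquires a $P$-reduction, first generically and then on all of $C_k$. Let $\E_M$ be the induced $M$-bundle.

By the Chebotarev theorem there are closed points $x\in C_k$ such that a standard pair exists over the completed local ring $\cO'[[z]]$ of $C_{\cO_F}$ at $x$; here $\cO'/\cO_F$ is unramified. Take the first such $x$ in a fixed enumeration. The data $(\lambda,x,\E_M)$ are locally constant on $\mathcal W$, because a small perturbation of a triple multiplies $h$, in suitable local trivializations, by an integral element congruent to $1$. They cut $\mathcal W$ into countably many open pieces. Fix one piece $\mathcal W_0$.

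Let $L^+G$ be the group scheme of arcs at $x$ over $\cO_F$, and let $K_m$ be its congruence subgroup modulo $z^m$. For $m\gg n\gg0$ put
\[
\Gamma=\lambda(z)^{-n}K_m\lambda(z)^n\subset L^+G,\qquad
U_n=\lambda(z)^{-n}L^+U\,\lambda(z)^n .
\]
The stack $\Bun_\Gamma$ of bundles with a $\Gamma$-level structure at $x$ is smooth over $\cO_F$. Both $U_n$ and the image of $\lambda$ normalize $\Gamma$, so they act on $\Bun_\Gamma$ by regluing at $x$.

A triple in $\mathcal W_0$ with a standard pair at $x$ gives two points $e_1,e_2\in\Bun_\Gamma(\cO_F)$ and an isomorphism $\lambda(\varpi)e_1\simeq e_2$ over $F$. Let $\mathcal W_1$ be the groupoid of such data arising in this way. It is locally isomorphic to $\Bun_\Gamma(F)$. Equip it with the geometric mean of the two measures given by the integral volume forms at $e_1$ and $e_2$.

Each fiber of $\mathcal W_1\to\mathcal W_0$ is a copy of the image of $L^+G(\cO_F)\cap\lambda(\varpi)^{-1}L^+G(\cO_F)\lambda(\varpi)$ in $(\Gamma\backslash L^+G)(\cO_F)$. This is a compact open set, and the relative measure on it does not depend on the triple. So, up to a positive factor, we may integrate over $\mathcal W_1$ instead of $\mathcal W_0$.

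The compact group $U_n(\cO_F)$ acts on $\mathcal W_1$ by
\[
(e_1,e_2)\mapsto(ue_1,u'e_2),\qquad u'=\lambda(\varpi)u\lambda(\varpi)^{-1}.
\]
Both $u$ and $u'$ are automorphisms of $\Bun_\Gamma$ over $\cO_F$, so the action preserves the measure. Since $u'\equiv1\pmod\varpi$, it does not change $\bar\E_2$. We may therefore replace $f(\bar\E_1)$ by its average over all regluings by $U_n(k)$.

Take $n$ so large that $H^1(C_k,\g_{i,\E_M}(nix))=0$ for all $i>0$. Write $\mathbb A$ for the adeles of $C_k$. Then the compact open subgroup of $U(\mathbb A)$ determined by $\E_M$ and $U_n(k)$ acts transitively on $U(k(C))\backslash U(\mathbb A)$. So the average is the constant term of $f$ along $P$ at $\E_M$, which is zero. \qed

\section{Proof of Proposition~\ref{half}}\label{S:iso}

\subsection{A symplectic form on $Q$}
Replace $R$ by the completion $\mathbf k[[t]]$ of its strict henselization. Lengths are unchanged, and the elements of $\Theta$ extend to logarithmic derivations. Fix a point $x$ in the support of $Q$. The completed local ring of $C_R$ at $x$ is $A=R[[z]]$, where $z$ is the difference of an \'etale coordinate on $C$ and an element of $R$. Thus $\partial z\in R$ for $\partial\in\Theta$. From now on all lattices are taken over $A$.

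Let $A'=\mathbf k((z))[[t]]$, and let $\Res:A'[1/t]\to K$ be the coefficient of $z^{-1}$. It kills $A[1/t]$ and maps $A'$ to $R$. Since $Q_x\otimes_AA'=0$, every $\xi\in\Lambda^+$ can be written as $\xi_1+\xi_2$ with $\xi_j\in\Lambda_j\otimes A'$. The term $\xi_1$ is unique up to $\Lambda^-\otimes A'$. For $\xi,\eta\in\Lambda^+$ put
\[
\{\xi,\eta\}=\Res\la\xi_1,\eta\ra=\Res\la\xi_1,\eta_2\ra\in K/R .
\]
This is well defined because $\Lambda^-$ and $\Lambda^+$ are dual. It is skew-symmetric because $\Res\la\xi,\eta\ra=0$. It vanishes for $\xi\in\Lambda^0$, so it is a form on $Q_x$.

The form is non-degenerate. Suppose that $\{\xi,\cdot\}=0$. Then the coordinates of $\xi_1$ in a basis of $\Lambda^-$ have polar parts with coefficients in $R$, so they lie in $A'+A[1/t]$. After changing $\xi_1$ by an element of $\Lambda^-\otimes A'$, we may assume that $\xi_1$, and hence $\xi_2$, lies in $\Lambda^-[1/t]$. As $A'\cap A[1/t]=A$, we get $\xi_j\in\Lambda_j$, that is, $\xi\in\Lambda^0$.

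An isotropic $R$-submodule of $Q_x$ therefore has at most half the length of $Q_x$. It remains to prove that
\begin{equation}\label{isotropy}
\{h^{-1}\partial h,\;h^{-1}\partial'h\}=0\qquad\text{for }\partial,\partial'\in\Theta .
\end{equation}

\subsection{A two-form on the big cell}
Let $T$ be a split maximal torus and $U^\pm$ opposite maximal unipotent subgroups. On $G^\circ=U^-TU^+$, with coordinates $u_-\tau u_+$, put
\[
\Phi=\bigl\langle\Ad(\tau)(du_+\,u_+^{-1})\wedge u_-^{-1}du_-\bigr\rangle .
\]

\begin{Lem}\label{dlog}
There is a finite open cover of $G$ on each member of which $\Phi$ is the sum of a regular form and a $\mathbb Q$-linear combination of forms $d\log f\wedge d\log f'$, with $f,f'\in F(G)^\times$.
\end{Lem}

\begin{proof}
The left translates of $G^\circ$ by representatives of the Weyl group cover $G$. So it suffices to show that $\dot s^*\Phi-\Phi$ is such a combination when $\dot s$ is the standard representative of the reflection in a simple root $\alpha$.

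Write an element of $G^\circ$ as $v_-mv_+$. Here $v_\pm$ lie in the unipotent radicals of the two opposite minimal parabolic subgroups attached to $\alpha$, and $m=x_{-\alpha}(b)\,\tau\,x_\alpha(a)$. Then
\[
\Phi=\bigl\langle\Ad(m)(dv_+\,v_+^{-1})\wedge v_-^{-1}dv_-\bigr\rangle+c_\alpha\,\alpha(\tau)\,da\wedge db,\qquad c_\alpha\in\mathbb Q .
\]
The first term is invariant under left translation by $\dot s$. A computation in $\SL(2)$ gives
\[
\dot s\,m=x_{-\alpha}(-1/b)\;\alpha^\vee(b)\tau\;x_\alpha\Bigl(a+\frac1{b\,\alpha(\tau)}\Bigr).
\]
Substituting, we get $\dot s^*\Phi-\Phi=-c_\alpha\,d\log\alpha(\tau)\wedge d\log b$.
\end{proof}

\subsection{Proof of \eqref{isotropy}}
Trivialize $\E_1$ and $\E_2$ over $A$. Then $h\in G(A[1/t])$, $\Lambda_1=\g(A)$ and $\Lambda_2=\Ad(h^{-1})\g(A)$. Write $h=k_2\lambda(t)k_1$ with $k_j\in G(A')$ and $\lambda$ antidominant.

We may multiply $h$ on either side by elements of the Zariski dense group $G(F)$. A general left multiplication puts $k_2$ in $G^\circ(A')$, and we move its $U^+$-component across $\lambda(t)$ into $k_1$. A general right multiplication then puts $k_1$ in $G^\circ(A')$, and we move its $U^-$-component to the left. We arrive at
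\[
h=u_-\tau u_+,\qquad u_\pm\in U^\pm(A'),\quad\tau\in\lambda(t)T(A').
\]
We may also assume that the finitely many functions occurring in Lemma~\ref{dlog} are defined and non-zero at $h\in G(\operatorname{Frac}A)$.

For $\xi=h^{-1}\partial h$ we can take
\[
\xi_1=u_+^{-1}\partial u_++\Ad(u_+^{-1})(\tau^{-1}\partial\tau),\qquad
\xi_2=\Ad(h^{-1})(\partial u_-\,u_-^{-1}).
\]
Here $\xi_1$ is integral because $\partial t/t\in R$. Define $\xi'_1,\xi'_2$ in the same way from $\xi'=h^{-1}\partial'h$. Then
\[
\la\xi_1,\xi_2'\ra=\la\Ad(\tau)(\partial u_+\,u_+^{-1}),\,u_-^{-1}\partial'u_-\ra,
\]
and skew-symmetry gives
\[
2\{\xi,\xi'\}=\Res\varphi\bmod R,\qquad\varphi=(h^*\Phi)(\partial,\partial')\in\operatorname{Frac}A .
\]
By Weierstrass division, $\Res\varphi$ is the sum of the residues of $\varphi\,dz$ at its poles $\zeta\in\overline K$ with $v(\zeta)>0$. We show that each residue is integral.

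Let $K'=K(\zeta)=\mathbf k((t^{1/e}))$, with ring of integers $R'$. The derivations $\partial,\partial'$ extend to $K'$ and are again logarithmic: they preserve $R'$, and $\partial y/y,\ \partial'y/y\in R'$ for all $y\in K'^\times$. Put $Z=z-\zeta$. Then $\partial Z,\partial'Z\in R'$ and $h\in G(K'[[Z]])$. Apply Lemma~\ref{dlog} near $h(\zeta)$. The regular form contributes no residue.

Consider a term $d\log f\wedge d\log f'$. Write $f(h)=yZ^m(1+O(Z))$ and $f'(h)=y'Z^{m'}(1+O(Z))$ with $y,y'\in K'^\times$. We have
\[
\partial\log f(h)=\partial Z\cdot\frac{d\log f(h)}{dZ}+\frac{\partial y}{y}+O(Z),
\]
and similarly for $f'$ and for $\partial'$. In the value of the two-form on $(\partial,\partial')$, the terms containing $\partial Z\,\partial'Z$ cancel. The residue at $Z=0$ is therefore
\[
\partial Z\Bigl(m\frac{\partial'y'}{y'}-m'\frac{\partial'y}{y}\Bigr)
-\partial'Z\Bigl(m\frac{\partial y'}{y'}-m'\frac{\partial y}{y}\Bigr),
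\]
which lies in $R'$. So $\Res\varphi$ is integral over $R$ and lies in $K$; hence it lies in $R$. This proves \eqref{isotropy} and Proposition~\ref{half}. \qed

\end{document}
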